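\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbf R}}
\newcommand{\p}{\partial}
\newcommand{\G}{{\mathcal G}}
\newcommand{\Hd}{{\mathcal H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\begin{document}

\title{Second order regularity for optimal transportation between unequal dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove $C^{2,\alpha}$ regularity for the nonlocal equation of McCann and Pass, which governs optimal transportation onto a target of lower dimension. The dimensions are arbitrary and the equation is not assumed to become local. For the quadratic cost, a uniformly convex source, and a closed submanifold of a uniformly convex hypersurface as target, the potential is $C^{1,1}$ on the whole target. It is $C^{2,\alpha}$ there if the source density is log-concave or the target is one-dimensional. For a class of costs which includes the quadratic cost onto any submanifold, both potentials are $C^{2,\alpha}$ outside closed sets of measure zero. In contrast with the case of equal dimensions, this partial regularity fails for general smooth costs.
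\end{abstract}

\section{Introduction}

When source and target have the same dimension, two kinds of theorem describe the smoothness of optimal maps. Convexity hypotheses yield regularity everywhere, as in the work of Caffarelli \cite{C92} \cite{C96}, Delano\"e \cite{D}, Urbas \cite{U}, and Ma, Trudinger and Wang \cite{MTW}. Without them, regularity persists outside a closed set of measure zero. This was shown by Figalli \cite{F} and Figalli and Kim \cite{FK} for the quadratic cost, and by De Philippis and Figalli \cite{DF} in general; see also \cite{GO} \cite{OPR}. The aim of this article is to prove theorems of both kinds when the target has lower dimension than the source.

We work in the following setting. Fix $m>n\ge1$ and put $k=m-n$. Let $X\subset\R^m$ be bounded and open. Let $Y$ be a relatively compact open subset of a smooth $n$-manifold, such as a bounded open subset of $\R^n$ or a closed manifold. Let $f$ and $g$ be positive probability densities on $X$ and $Y$, with $f$ extended by zero. The surplus $s$ is smooth near $\bar X\times\bar Y$, and is twisted and non-degenerate: $y\mapsto D_xs(x,y)$ is an injective immersion of $\bar Y$ for each $x\in\bar X$. Among maps pushing $f$ forward to $g$, an essentially unique $F$ maximizes $\int s(x,F(x))f(x)dx$. There are Lipschitz, semiconvex potentials
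\[
u(x)=\max_{y\in\bar Y}\,s(x,y)-v(y),\qquad v(y)=\max_{x\in\bar X}\,s(x,y)-u(x)
\]
such that $F(x)$ is the unique minimizer of $v-s(x,\cdot)$ wherever $u$ is differentiable \cite{V}. For a function $w$ on $\bar Y$, set
\begin{align*}
Z_w(y)&:=\{x\in\bar X\mid y\text{ minimizes }w-s(x,\cdot)\text{ on }\bar Y\},\\
X_1(y,p)&:=\{x\in\bar X\mid D_ys(x,y)=p\}.
\end{align*}
McCann and Pass \cite{MP} showed that $v$ is characterized by the equation
\begin{equation}\label{PDE}
\G[v](y):=\int_{Z_v(y)}\frac{\det[D^2v(y)-D^2_{yy}s(x,y)]}{\sqrt{\det[D^2_{yx}s\,D^2_{xy}s]}}\,f(x)\,d\Hd^k(x)=g(y)\quad\text{[a.e.]}.
\end{equation}
It is nonlocal, because the subset $Z_v(y)$ of $X_1(y,Dv(y))$ depends on all the values of $v$.

The regularity known for \eqref{PDE} relies on removing this nonlocality. Pass \cite{P} identified problems which reduce to equal dimensions. Chiappori, McCann and Pass \cite{CMP} treated $n=1$ under a nestedness condition. In \cite{MP}, assuming \eqref{PDE} reduces to a local equation, $C^{2,\alpha}$ solutions are bootstrapped to higher regularity, and $C^{1,1}$ and $C^{2,1}$ regularity are proved for $n=1$. Second order smoothness of $v$ in general is posed there as an open question. We know of no subsequent answer.

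Our first result, Theorem \ref{T:partial} of \S\ref{S:partial}, states that $u$ and $v$ are $C^{2,\alpha}$, and $F$ is a $C^{1,\alpha}$ submersion, outside closed null sets. It uses two hypotheses.

\begin{assumption}[H\"older data]\label{A:data}
For some $0<\alpha<1$, $f\in C^{0,\alpha}(\bar X)$ and $g\in C^{0,\alpha}_{loc}(Y)$. Moreover, either $f$ tends to zero at $\p X$, or whenever $X_1(y_0,p_0)$ meets $X$,
\[
\Hd^k\{x\in X_1(y,p)\mid \dist(x,\p X)\le t\}\le Ct^\alpha
\]
for all $t>0$ and all $(y,p)$ near $(y_0,p_0)$.
\end{assumption}

\begin{assumption}[Critical points are minima]\label{A:min}
Let $y\in Y$, and let $\sigma$ be one of the functions $s(\cdot,y')-s(\cdot,y)$ with $y'\in\bar Y$, or $D^2_{yy}s(\cdot,y)(e,e)$ with $e\in T_yY$. If $x\in X_1(y,p)$ and $D\sigma(x)$ lies in the span of the vectors $D_xs_{y_i}(x,y)$, then $x$ minimizes $\sigma$ on $X_1(y,p)$.
\end{assumption}

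The layer bound in Assumption \ref{A:data} holds if $\p X$ is $C^1$ and transversal to the level sets, or if $X$ is convex and the level sets are affine. Assumption \ref{A:min} holds whenever $s$ is affine in $x$. Thus the theorem covers the quadratic cost from any bounded convex domain onto any submanifold of $\R^m$. For $n=1$, Assumption \ref{A:min} also follows from the enhanced twist and linear independence hypotheses of \cite[\S\S7--8]{MP}, imposed on $\bar X\times\bar Y$.

One might hope to dispense with Assumption \ref{A:min}, since no such condition is needed in \cite{DF}. Our second result, Theorem \ref{T:counter}, shows this is impossible for every $m>n$, even with $C^\infty$ data. For $n=1$ we determine what survives: $v$ is $C^{1,1}$ outside a closed null set (Proposition \ref{P:n1}).

Our third result, Theorem \ref{T:global} of \S\ref{S:global}, has no singular set. For the quadratic cost, it shows $v\in C^{1,1}(Y)$ when $X$ is uniformly convex and $Y$ is a closed submanifold of a uniformly convex hypersurface, for instance of a sphere. If $f$ is log-concave or $n=1$, then $v\in C^{2,\alpha}(Y)$ for every $\alpha<1$. No smallness or symmetry is required.

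Two questions remain open. We do not know whether log-concavity is needed in this last statement when $n\ge2$. Nor do we know whether, for $n\ge2$, a weaker form of partial regularity holds without Assumption \ref{A:min}.

\section{Pointwise forms of the nonlocal equation}\label{S:pointwise}

Fix $(x_0,y_0)\in X\times Y$, put $p_0=D_ys(x_0,y_0)$, and choose a chart of $Y$ containing $\bar B_2(y_0)$. For $y$ near $y_0$ and $y'\in\bar Y$, let $|y'-y|$ be the coordinate distance if $y'\in B_1(y)$, and $1$ otherwise. We say $x$ {\em $\kappa$-exposes} $y$ if
\begin{equation}\label{expose}
v(y')-s(x,y')\ge v(y)-s(x,y)+\kappa|y'-y|^2\qquad\text{for all }y'\in\bar Y.
\end{equation}
We call $(p,Q)$ a {\em subjet} of $w$ at $y$ if $w(y+h)\ge w(y)+p\cdot h+\frac12Q(h,h)+o(|h|^2)$, and a {\em superjet} if the reverse inequality holds.

Near $\bar X$, the equation $D_ys(\cdot,y_0)=p_0$ defines a smooth $k$-manifold. Let $N'\Subset N$ be small neighbourhoods of $X_1(y_0,p_0)$ in it, with surface measure $d\xi$. The implicit function theorem provides a neighbourhood $U$ of $(y_0,p_0)$ and a smooth map $\chi(\xi,y,p)$ on $N\times U$ such that
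\[
\chi(\xi,y_0,p_0)=\xi,\qquad D_ys(\chi,y)=p,\qquad X_1(y,p)\subset\chi(N',y,p),
\]
and $(\xi,p)\mapsto\chi$ is a diffeomorphism onto its image. Put
\[
A(\xi,y,p)=D^2_{yy}s(\chi,y),\qquad\omega(\xi,y,p)=f(\chi)\,|\det D_{(\xi,p)}\chi|.
\]
Then $\omega\,d\xi$ is the measure against which $\det[D^2v-A]$ is integrated in \eqref{PDE}. Under Assumption \ref{A:data}, $\omega$ is bounded and $(y,p)\mapsto\omega\in L^1(N)$ is $\alpha$-H\"older.

Differentiating $D_ys(\chi,y)=p$ shows that
\begin{equation}\label{Jac}
(\xi,y)\mapsto\chi(\xi,y,Dw(y))\ \text{ pulls }f\,dx\text{ back to }|\det[D^2w-A]|\,\omega\,d\xi\,dy.
\end{equation}
If $w$ is semiconvex, then $Dw$ is countably Lipschitz on the set where $w$ is twice differentiable. By the twist condition, $w-s(x,\cdot)$ has a unique minimizer for a.e.\ $x$. As in \cite[\S2]{MP}, the area formula therefore gives
\begin{equation}\label{mass}
\int_\Omega\G[w]=\int_{Z_w(\Omega)}f
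\end{equation}
for Borel sets $\Omega\subset Y$ on which $w$ is twice differentiable. Taking $w=v$ yields \eqref{PDE}.

\begin{lemma}[Viscosity inequalities]\label{L:visc}
Under Assumption \ref{A:data}, let $(y,p)\in U$ and evaluate $\chi,A,\omega$ at $(\xi,y,p)$.

(a) If $(p,Q)$ is a superjet of $v$ at $y$, then $Q\ge A$ on $Z:=\{\xi\mid\chi\in Z_v(y)\}$, and $g(y)\le\int_Z\det[Q-A]\,\omega\,d\xi$.

(b) If $(p,Q)$ is a subjet of $v$ at $y$, then $g(y)\ge\int_{Z^\circ}\det[Q-A]\,\omega\,d\xi$. Here $Z^\circ$ is the set of $\xi$ for which $\chi\in X$, $Q>A$, and $y$ is the only minimizer of $v-s(\chi,\cdot)$.
\end{lemma}

\begin{proof}
(a) Each $x\in Z_v(y)$ satisfies $D_ys(x,y)=p$ and $D^2_{yy}s(x,y)\le Q$. Let $\varphi$ be the quadratic polynomial with $2$-jet $(v(y),p,Q+\varepsilon I)$ at $y$. In a small ball $B$ about $y$, the open sets $\Omega_t=\{v>\varphi-t\}$ shrink to $y$ as $t\downarrow0$. If $F(x)\in\Omega_t$, then $\varphi-s(x,\cdot)$ is smaller at $F(x)$ than anywhere on $\bar B\setminus\Omega_t$. So it has a critical point $y_1\in\Omega_t$, and $x=\chi(\xi,y_1,D\varphi(y_1))$. By compactness, $\xi$ lies in a neighbourhood $Z_t$ of $Z$ which shrinks to $Z$. Thus \eqref{Jac} gives
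\[
\int_{\Omega_t}g\le\int_{\Omega_t}\int_{Z_t}|\det[D^2\varphi-A]|\,\omega\,d\xi\,dy_1.
\]
Divide by $|\Omega_t|$, then let $t\to0$ and $\varepsilon\to0$.

(b) Take a compact $Z'\subset Z^\circ$, and $\varepsilon>0$ with $Q-\varepsilon I>A$ on $Z'$. Let $\varphi$ have $2$-jet $(v(y),p,Q-\varepsilon I)$, and put $\Omega_t=\{v<\varphi+t\}\cap B$. For $(\xi,y_1)\in Z'\times\Omega_t$ let $x=\chi(\xi,y_1,D\varphi(y_1))$. If $B$ and then $t$ are small, $\varphi-s(x,\cdot)$ is strictly convex on $B$ with its minimum at $y_1$. In particular $(\xi,y_1)\mapsto x$ is injective. By compactness, all minimizers of $v-s(x,\cdot)$ lie in $B$. They lie in $\Omega_t$, since on $B\setminus\Omega_t$
\[
v-s(x,\cdot)\ge\varphi(y_1)+t-s(x,y_1)>v(y_1)-s(x,y_1).
\]
Hence $\int_{\Omega_t}g\ge\int_{\Omega_t}\int_{Z'}\det[D^2\varphi-A]\,\omega$. Pass to the limit as before, and exhaust $Z^\circ$.
\end{proof}

The next lemma controls how many points of a level set are close to being indifferent between $y$ and a competitor $y'$. It is the only place where Assumption \ref{A:min} is used.

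\begin{lemma}[Thin layers]\label{L:layer}
Under Assumption \ref{A:min}, given $\kappa>0$ one can choose $N,N',U$ and $C$ so that the following holds. Let $(y,p)\in U$, and
\[
\sigma_{y'}(\xi)=\frac{s(\chi,y')-s(\chi,y)}{|y'-y|^2},\qquad H=\max_{y'}\,[\sigma_{y'}-c(y')],
\]
where $c$ is continuous and $y'$ ranges over a compact subset of $\bar Y\setminus\{y\}$. Then $H$ is $C$-Lipschitz. If $H(\xi_*)\le-\kappa$ for some $\xi_*$ with $\chi(\xi_*,y,p)\in\bar X$, then
\[
|\{\xi\in N'\mid |H(\xi)|\le t\}|\le Ct\qquad\text{for all }t>0.
\]
\end{lemma}

\begin{proof}
Since $D_ys(\chi,y)=p$ is independent of $\xi$, Taylor's formula bounds $\sigma_{y'}$ in $C^3(N)$ modulo constants, uniformly in $(y,p,y')$. So $H$ is uniformly Lipschitz and semiconvex. As $(y,p)\to(y_0,p_0)$, every limit of the $\sigma_{y'}$ modulo constants is a positive multiple of a function listed in Assumption \ref{A:min}. By compactness, for $N$ and $U$ small there is thus $c_0>0$ such that
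\[
\sigma_{y'}(\xi)-\sigma_{y'}(\xi_*)\ge\kappa/2\quad\Longrightarrow\quad|D\sigma_{y'}(\xi)|\ge c_0.
\]
Applied to a maximizing $y'$, this gives $|DH|\ge c_0$ a.e.\ on $\{H\ge-\kappa/2\}$. The measure $\Delta H$ has uniformly bounded mass on compact subsets of $N$. Test it against $\eta\max\{-t,\min\{H,t\}\}$, where the cutoff $\eta\ge0$ equals $1$ on $N'$. This gives $\int_{N'\cap\{|H|<t\}}|DH|^2\le Ct$, which proves the claim for $t<\kappa/2$. For larger $t$ it is trivial.
\end{proof}

\section{Flatness implies $C^{2,\alpha}$ regularity}\label{S:flat}

The theorem of this section follows the iteration of Caffarelli \cite{C89} and the small perturbation method of Savin \cite{S}. The additional difficulty is that $Z_v(y)$ is determined by competitors at every scale. We show that their total effect on the equation is negligible compared with the flatness at the current scale.

\begin{theorem}[Regularity near flat points]\label{T:flat}
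Under Assumptions \ref{A:data} and \ref{A:min}, fix $(x_0,y_0)\in X\times Y$ and $\kappa,\Lambda>0$. There are $\delta,R_0,C>0$ such that the following holds for $(x_*,\bar y)$ near $(x_0,y_0)$ and $0<R\le R_0$. Suppose $x_*$ $\kappa$-exposes $\bar y$, and
\[
|v-P_0|\le\delta^5R^2\quad\text{on }B_{2R}(\bar y),
\]
where $P_0$ is a quadratic polynomial with $P_0(\bar y)=v(\bar y)$, $DP_0(\bar y)=D_ys(x_*,\bar y)$ and $|D^2P_0|\le\Lambda$. Then $v$ is $C^{2,\alpha}$ on $B_{\delta^2R/2}(\bar y)$, with $[D^2v]_\alpha\le CR^{-\alpha}$ there.
\end{theorem}

We first prove an approximation lemma which needs only test functions of bounded size.

\begin{lemma}[Harmonic approximation]\label{L:harm}
For each $\mu>0$ there are $K,\eta>0$ with the following property. Let $w\in C(\bar B_1)$, $|w|\le1$ and $\gamma\in\R$. Suppose $\tr M\le\gamma+\eta$ whenever $(q,M)$ is a subjet of $w$ at some $y\in B_{1/2}$ with $|q|,|M|\le K$ and
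\begin{equation}\label{global touch}
w(y')\ge w(y)+q\cdot(y'-y)-K|y'-y|^2\quad\text{on }\bar B_1.
\end{equation}
Suppose the same for $(-w,-\gamma)$. Then there is a quadratic polynomial $\Pi$, with coefficients bounded by $C(n)$, such that $|w-\Pi|\le\mu+C(n)|y|^3$ on $B_{1/16}$.
\end{lemma}

\begin{proof}
Minimizing $\pm w+16|y|^2$ gives $|\gamma|\le32n+\eta$. For small $t>0$ let
\[
w_t(z)=\min_{y\in\bar B_1}\,w(y)+\frac{|y-z|^2}{2t},\qquad w^t=-(-w)_t.
\]
Let $z\in B_{1/4}$ be a point where the semiconcave function $w_t$ is twice differentiable. Put $q=Dw_t(z)$, $B=I-tD^2w_t(z)\ge0$ and $S=(B+t^2I)^{-1}$. The minimizer is $y=z-tq$, we have $|q|\le2/\sqrt t$, and \eqref{global touch} holds with $1/2t$ in place of $K$. Expand the inequality
\[
w(y+h)\ge w_t(z+Sh)-|z+Sh-y-h|^2/2t
\]
in $h$. This gives a subjet with Hessian $(2S-I-SBS)/t\ge(S-I)/t$. So if $K\ge t^{-3}$, then $\tr S\le n+t(\gamma+\eta)$.

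This has two consequences. First, $S\ge2I-S^{-1}$ yields $\Delta w_t\le\gamma+\eta+nt$ on $B_{1/4}$, a.e.\ and hence in distributions. Second, the arithmetic-geometric mean inequality yields $\det B=\det(I-t^2S)/\det S\ge1-Ct$. The map $z\mapsto y$ is the gradient of a convex function with Hessian $B$, and moves points by at most $2\sqrt t$. So these points $y$ cover $B_{1/4}$ up to measure $C\sqrt t$. At each of them, the paraboloid bound gives $w_{t^2}(y)\ge w(y)-t^2|q|^2\ge w(y)-4t$.

Take $K=t^{-6}$, so that the above applies to $\pm w$ with parameters $t$ and $t^2$. The function $w^{t^2}-w_{t^2}$ takes values in $[0,2]$, has integral at most $C\sqrt t$ over $B_{1/4}$, and has Laplacian at least $-2(\eta+nt^2)$. By the mean value inequality it is at most $C(\sqrt t+\eta)$ on $\bar B_{1/8}$. Solve $\Delta h=\gamma$ in $B_{1/8}$ with $h=w$ on the boundary. Since $w_{t^2}\le w\le w^{t^2}$, the maximum principle gives $|w-h|\le C(\sqrt t+\eta)$. Choose $t,\eta$ small and let $\Pi$ be the Taylor polynomial of $h$ at $0$.
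\end{proof}

\begin{proof}[Proof of Theorem \ref{T:flat}]
We shall choose $\theta$, then $K$ and $\eta$, then $\delta$. Put $R_0=\delta^{2/\alpha}$, $r_0=\delta^2R$, $r_j=\theta^jr_0$ and $\epsilon_j=\theta^{j\alpha}\delta$. For each $z\in B_{r_0}(\bar y)$ we construct quadratic polynomials $P_j$ with
\begin{equation}\label{induct}
|v-P_j|\le\epsilon_jr_j^2,\qquad|P_{j+1}-P_j|\le C\epsilon_jr_j^2\qquad\text{on }B_{r_j}(z).
\end{equation}
The theorem then follows from Campanato's characterization of $C^{2,\alpha}$. The first inequality holds for $j=0$.

Suppose $P_0,\dots,P_j$ have been found. Write $P,r,\epsilon$ for $P_j,r_j,\epsilon_j$, and put $Q=D^2P$, $E=v-P$ and $\epsilon(\rho)=\min\{\delta,\epsilon(\rho/r)^\alpha\}$. Summing \eqref{induct} gives $|D^i(P-P_0)(z)|\le C\delta r_0^{2-i}$ for $i\le2$, and
\begin{equation}\label{growth}
|E|\le C\epsilon(\rho)\rho^2\quad\text{on }B_\rho(z),\qquad r\le\rho\le R.
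\end{equation}
Our choices also ensure $r/R\le\delta\epsilon$, $r^\alpha\le\delta\epsilon$, and $\rho\le\epsilon(\rho)$ for $r\le\rho\le R$. Constants may depend on $\theta$ and $K$, but not on $j,z,R$ or $\delta$.

{\em Step 1: a reference contact set.} Let $\bar x,\bar A,\bar\omega$ denote $\chi,A,\omega$ at $(\xi,z,DP(z))$, and let $\lambda(\xi)$ be the least eigenvalue of $Q-\bar A$. For $y'\in\bar Y$ with $\rho:=|y'-z|\ge r$, define
\[
h(\xi,y')=\frac{s(\bar x,y')-s(\bar x,z)-v(y')+P(z)}{\rho^2},\qquad H(\xi)=\max_{y'}h(\xi,y').
\]
By \eqref{growth}, with $e=(y'-z)/\rho$,
\begin{equation}\label{expand}
h=-\tfrac12(Q-\bar A)(e,e)+O(\epsilon(\rho))\quad\text{if }\rho\le R,\qquad\text{so}\quad H\ge-\lambda/2-C\epsilon.
\end{equation}
Write $x_*=\chi(\xi_*,\bar y,DP_0(\bar y))$. Using \eqref{expose} at distance $R$ from $\bar y$ gives $\lambda(\xi_*)\ge2\kappa-C\delta$. Hence $h(\xi_*,y')\le-\kappa+C\delta$ for $\rho\le R$. For $\rho\ge R$, the numerator of $h(\xi_*,y')$ differs from $s(x_*,y')-s(x_*,\bar y)-v(y')+v(\bar y)$ by $O(r_0\rho)=O(\delta^2\rho^2)$. Thus $H(\xi_*)\le-\kappa/2$ for small $\delta$, and Lemma \ref{L:layer} applies to $H$. Set
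\[
G_0=\int_{\{H\le0\}}\det[Q-\bar A]\,\bar\omega\,d\xi,\qquad a=\int_{\{H\le0\}}\cof[Q-\bar A]\,\bar\omega\,d\xi.
\]
On $\{H\le0\}$ we have $\lambda\ge-C\epsilon$. On a ball of fixed size about $\xi_*$ we have $H\le0$, $\lambda\ge\kappa$ and $\bar\omega\ge c$. So for small $\delta$, the eigenvalues of $a$ lie between positive constants independent of $\theta$ and $K$.

{\em Step 2: linearization.} Let $y\in B_{r/2}(z)$ and $|q|,|M|\le K$. Put $p=DP(y)+\epsilon rq$ and $\gamma=(g(z)-G_0)/\epsilon$. We claim:
\begin{enumerate}
\item[(i)] if $(p,Q+\epsilon M)$ is a superjet of $v$ at $y$, then $\tr(aM)\ge\gamma-C\delta^{1-\alpha}$;
\item[(ii)] if it is a subjet, and $E(y')\ge E(y)+\epsilon rq\cdot(y'-y)-K\epsilon|y'-y|^2$ on $B_r(z)$, then $\tr(aM)\le\gamma+C\delta^{1-\alpha}$.
\end{enumerate}
Let $x,A,\omega$ denote $\chi,A,\omega$ at $(\xi,y,p)$, so that $|x-\bar x|\le Cr$. Put $\mathcal D=\det[Q+\epsilon M-A]$. Then $|\mathcal D|\le C(|\lambda|+\epsilon)$, and by Assumption \ref{A:data}
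\begin{equation}\label{linear}
\int_{\{H\le0\}}\mathcal D\,\omega\,d\xi=G_0+\epsilon\tr(aM)+O(\delta\epsilon),\qquad g(y)=g(z)+O(\delta\epsilon).
\end{equation}
For a large constant $C_1$ define
\[
\mathcal B=\{|H|\le C_1r/R\}\cup\{|H|\le C_1\delta\ \text{ and }\ |\lambda|\le C_1\epsilon|H|^{-\alpha}\}.
\]
Lemma \ref{L:layer} gives
\begin{equation}\label{bad}
\int_{\mathcal B}|\mathcal D|\,\omega\,d\xi\le C\frac rR+C\epsilon\int_{N'\cap\{|H|\le C_1\delta\}}|H|^{-\alpha}d\xi\le C\epsilon\,\delta^{1-\alpha}.
\end{equation}
By \eqref{expand}, any point with $H\le0$ and $\lambda\le C_2\epsilon$ lies in $\mathcal B$, if $C_1$ is large in terms of $C_2$. So on $\{H\le0\}\setminus\mathcal B$ we may assume $\lambda>C_2\epsilon$ with $C_2$ large. In particular $Q+\epsilon M>A$ there. In view of Lemma \ref{L:visc}, \eqref{linear} and \eqref{bad}, it now suffices to show
\[
Z\cap\{H>0\}\subset\mathcal B\ \text{ in case (i)},\qquad\{H\le0,\ \omega>0\}\setminus Z^\circ\subset\mathcal B\ \text{ in case (ii)}.
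\]

Let $b(\xi,y')=s(x,y')-s(x,y)-v(y')+v(y)$. We have $s(x,z)-s(x,y)+v(y)-P(z)=O(r^2)$, and replacing $x$ by $\bar x$ changes $s(x,y')-s(x,z)$ by $O(r\rho)$. Therefore
\begin{equation}\label{shift}
|b/\rho^2-h|\le Cr/\rho\qquad\text{for }\rho\ge r.
\end{equation}

In case (i), let $\xi\in Z$ and $H(\xi)=h(\xi,y')>0$. As $b\le0$, \eqref{shift} gives $H\le Cr/\rho$. If $\rho\ge R$ then $\xi\in\mathcal B$. Otherwise \eqref{expand} gives $0<H\le-\lambda/2+C\epsilon(\rho)$, while $Q+\epsilon M\ge A$ gives $\lambda\ge-C\epsilon$. Hence $H+|\lambda|\le C\epsilon(\rho)$. Since $\rho/r\le C/H$, we have $\epsilon(\rho)\le\min\{\delta,C\epsilon H^{-\alpha}\}$, so $\xi\in\mathcal B$.

In case (ii), let $H(\xi)\le0$, $\omega>0$, $\lambda>C_2\epsilon$ and $\xi\notin Z^\circ$. Then $b(\xi,y')\ge0$ for some $y'\ne y$. On $B_r(z)$, the hypothesis on $E$ gives $b\le(C\epsilon-\lambda/2)|y'-y|^2$. So $\rho\ge r$, and \eqref{shift} gives $|H|\le Cr/\rho$. If $\rho\ge R$ then $\xi\in\mathcal B$. Otherwise, Taylor expansion at $y$ and \eqref{growth} give
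\[
0\le b\le-\tfrac12\lambda|y'-y|^2+C\epsilon(\rho)\rho^2,\qquad|y'-y|\ge\rho/2.
\]
Thus $\lambda\le C\epsilon(\rho)\le C\min\{\delta,\epsilon|H|^{-\alpha}\}$, and $|H|\le C\delta$ by \eqref{expand}. Again $\xi\in\mathcal B$, and the claim follows.

{\em Step 3: iteration.} Let $T=ca^{1/2}$, where the fixed constant $c$ makes $|T|\le1/2$. Put $w(y)=E(z+rTy)/(\epsilon r^2)$. Since $|E|\le\epsilon r^2$ on $B_r(z)$, a bound \eqref{global touch} for $w$ implies the bound on $E$ in (ii), with a larger $K$. So for any $\mu>0$, Step 2 verifies the hypotheses of Lemma \ref{L:harm} for $(w,c^2\gamma)$ once $\delta$ is small. We obtain $P_{j+1}$ satisfying the second inequality of \eqref{induct}, and
\[
|v-P_{j+1}|\le(\mu+C_0\theta^3)\epsilon r^2\quad\text{on }B_{\theta r}(z),
\]
with $C_0$ independent of $\theta$. Choose $\theta$ so small that $C_0\theta^3\le\theta^{2+\alpha}/2$, and take $\mu=\theta^{2+\alpha}/2$. This closes the induction.
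\end{proof}

\section{Partial regularity and its limits}\label{S:partial}

\begin{theorem}[Partial regularity]\label{T:partial}
Under Assumptions \ref{A:data} and \ref{A:min}, there are open sets $X'\subset X$ and $Y'\subset Y$ of full measure such that $v\in C^{2,\alpha}_{loc}(Y')$, $u\in C^{2,\alpha}_{loc}(X')$, and $F:X'\to Y'$ is a $C^{1,\alpha}_{loc}$ submersion with
\[
D^2v(F(x))-D^2_{yy}s(x,F(x))>0\qquad\text{for all }x\in X'.
\]
\end{theorem}

\begin{proof}
For a.e.\ $x_0\in X$, $u$ is twice differentiable at $x_0$. Since $F_\#f=g$, we may also assume $y_0=F(x_0)\in Y$ and $v$ is twice differentiable at $y_0$. Given $y'\in\bar Y$, let $d=D_xs(x_0,y')-D_xs(x_0,y_0)$. Twist and non-degeneracy give $|d|\ge c|y'-y_0|$. As $Du(x_0)=D_xs(x_0,y_0)$, for small $t>0$ independent of $y'$ we have
\[
v(y')\ge s(x_0+td,y')-u(x_0+td)\ge s(x_0,y')-u(x_0)+(t-Ct^2)|d|^2.
\]
So $x_0$ $\kappa$-exposes $y_0$ for some $\kappa>0$. Apply Theorem \ref{T:flat} with $P_0$ the Taylor polynomial of $v$ at $y_0$ and $R$ small. Then $v$ is $C^{2,\alpha}$ near $y_0$, and $D^2v(y_0)>D^2_{yy}s(x_0,y_0)$.

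For $x$ near $x_0$, all minimizers of $v-s(x,\cdot)$ lie in a ball about $y_0$ on which this function is uniformly convex. The implicit function theorem, applied to $Dv(y)=D_ys(x,y)$, shows $F$ is $C^{1,\alpha}$ near $x_0$, with $DF=[D^2v-D^2_{yy}s]^{-1}D^2_{yx}s$ of rank $n$. Also $Du=D_xs(\cdot,F)$ is $C^{1,\alpha}$ there. Let $X'$ be the union of these neighbourhoods and $Y'=F(X')$. Then $Y'$ is open and carries all the mass of $g>0$.
\end{proof}

\begin{theorem}[Failure for general surpluses]\label{T:counter}
For every $m>n\ge1$ there are a smooth, twisted, non-degenerate surplus, connected sets $X$ and $Y$, and smooth densities satisfying Assumption \ref{A:data}, such that $v$ is not $C^2$ on any open set of full measure in $Y$, and $F$ is not $C^1$ on any open set of full measure in $X$.
\end{theorem}

\begin{proof}
First take $(m,n)=(2,1)$ and $Y=(-3,3)$. Let $\mathcal C\subset[-1,1]$ be a Cantor set of positive measure containing $\pm1$, with gaps $(c_j-r_j,c_j+r_j)$. Choose a smooth even function $\beta$, supported in $[-1,1]$, which is negative for $|t|<1/2$, positive for $1/2<|t|<1$, and has $\int\beta>0$. Define $a\in(1/2,1)$ by $\int_0^a\beta=0$. Let $W$ be a smooth function with $W''>0$ for $|y|>1$ and
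\[
W''(y)=\sum_j\varepsilon_j\,\beta\Big(\frac{y-c_j}{r_j}\Big)\quad\text{on }[-1,1],
\]
where $\varepsilon_j>0$ decays rapidly. Let $V$ be obtained from $W$ by affine interpolation on each interval $I_j=(c_j-ar_j,c_j+ar_j)$. The choice of $a$ shows $V\le W$, $V\in C^{1,1}$, and $V''=W''1_{Y\setminus\cup I_j}\ge0$. The function $V''$ jumps at the endpoints of each $I_j$, and these accumulate at every point of $\mathcal C$.

Choose $b\in C_c^\infty(-2,2)$ with $b''=\varepsilon$ on $[-3/2,3/2]$ and $|b''|\le C\varepsilon$. If $\varepsilon$ and then the $\varepsilon_j$ are small,
\[
v:=b+W-V/2
\]
is uniformly convex. Note that $v-b\ge V/2$, with equality off $\cup I_j$. Put
\[
s(x,y)=x_1y+\vartheta(x_2)b(y),
\]
where $\vartheta:\R\to[0,1]$ is smooth, zero for $x_2\le0$ and one for $x_2\ge1$. Let $J=v'([-2,2])$. Choose $0\le f\in C_c^\infty(\R^2)$ so that $X=\{f>0\}$ is a connected horseshoe projecting onto $v'(Y)$. Arrange that for $x_1\in J$, the slice $f(x_1,\cdot)$ has unit mass on each of $\{x_2<0\}$ and $\{x_2>1\}$, and none in between.

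Let $F(x)$ minimize $v-s(x,\cdot)$. For $x_1\notin J$, the point $(v')^{-1}(x_1)$ minimizes both $v-x_1y$ and $v-b-x_1y$, so it equals $F(x)$. For $x_1\in J$, we have $F(x)=(v')^{-1}(x_1)$ if $x_2<0$, and $F(x)=(V'/2)^{-1}(x_1)$ a.e.\ if $x_2>1$. Thus $g=F_\#f$ equals
\[
v''+V''/2=b''+W''\qquad\text{on }[-2,2].
\]
Near $\{|y|\ge2\}$ it equals $v''(y)\int f(v'(y),x_2)dx_2$. So $g$ is smooth and positive on $Y$. After normalizing the masses, duality shows that $F$ is the optimal map and $v$ its potential. Now $v$ is not $C^2$ near any point of $\mathcal C$, and $F$ is not $C^1$ near any $x\in X$ with $x_1\in v'(\mathcal C)$ and $x_2<0$. Both sets have positive measure.

For general $(m,n)$, add $\tilde x\cdot\tilde y$ to $s$, where $\tilde x,\tilde y\in\R^{n-1}$ carry the same smooth bump density. Then add $m-n-1$ source variables on which $s$ does not depend.
\end{proof}

For one-dimensional targets this example is as bad as possible.

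\begin{proposition}[Arbitrary surpluses when $n=1$]\label{P:n1}
If $n=1$ and Assumption \ref{A:data} holds, then $v'$ and $F$ are locally Lipschitz on open sets of full measure.
\end{proposition}

\begin{proof}
Take $(x_0,y_0)$ as in the proof of Theorem \ref{T:partial}, with \eqref{PDE} holding at $y_0$. Suppose \eqref{PDE} holds at points $y_j\to y_0$ and $v''(y_j)\to q\in\R$. The sets $Z_v(y_j)$ accumulate only in $Z_v(y_0)$, so $g(y_0)\le\int_Z(q-A)_+\,\omega\,d\xi$, with $Z$ as in Lemma \ref{L:visc} at $y_0$. Comparing with \eqref{PDE} at $y_0$ forces $q\ge v''(y_0)>s_{yy}(x_0,y_0)$.

Since $v$ is semiconvex, it follows that for $x$ near $x_0$ the function $v-s(x,\cdot)$ is uniformly convex on a fixed interval about $y_0$ containing its minimizers. So $F$ is Lipschitz near $x_0$. Let $y_1<y_2$ be differentiability points of $v$ close to $y_0$. Each $x$ near $x_0$ with $s_y(x,y_1)>v'(y_1)$ and $s_y(x,y_2)<v'(y_2)$ has $F(x)\in(y_1,y_2)$. These points fill a volume of at least $c[v'(y_2)-v'(y_1)]-C(y_2-y_1)$. Mass balance gives $v'(y_2)-v'(y_1)\le C(y_2-y_1)$.
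\end{proof}

\section{Global regularity for curved targets}\label{S:global}

From now on $Y\subset\R^m$ is a smooth compact $n$-submanifold without boundary, $g$ is a density with respect to $\Hd^n$, and $s(x,y)=x\cdot y$. This surplus is equivalent to the quadratic cost. We assume that for some $c_0>0$,
\begin{equation}\label{Xconvex}
B\big(\tfrac12(x_++x_-),\,c_0|x_+-x_-|^2\big)\subset X\qquad\text{for all }x_\pm\in\bar X,
\end{equation}
and that for each $y\in Y$ there is a unit vector $\tau=\tau(y)$, necessarily normal to $Y$, with
\begin{equation}\label{Ycurved}
\tau\cdot(y'-y)\le-c_0|y'-y|^2\qquad\text{for all }y'\in Y.
\end{equation}
Condition \eqref{Xconvex} is uniform convexity of $X$. Condition \eqref{Ycurved} holds whenever $Y$ lies in the boundary of a uniformly convex body. We do not assume $Y$ is connected.

\begin{theorem}[Regularity on the whole target]\label{T:global}
Assume \eqref{Xconvex}--\eqref{Ycurved}, $\log f\in C^2(\bar X)$ and $\log g\in C^2(Y)$. Then

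(a) $v\in C^{1,1}(Y)$;

(b) if $\log f$ is concave or $n=1$, then $v\in C^{2,\alpha}(Y)$ for every $\alpha<1$.
\end{theorem}

We prove (a) here and (b) in \S\ref{S:EK}. Write $\pi_y$ and $\pi_y^\perp$ for the projections onto the tangent and normal spaces of $Y$ at $y$. Each $Z_w(y)$ is now convex. At points of twice differentiability it lies in a translate of the normal space, and
\[
\G[w](y)=\int_{Z_w(y)}\det\nabla^2\big(w-s(x,\cdot)\big)(y)\,f(x)\,d\Hd^k(x).
\]
The next lemma adapts a volume argument of Loeper \cite{L}.

\begin{lemma}[Estimate at deep contact points]\label{L:deep}
Let $x\in Z_v(y)$ with $\dist(x,\p X)\ge\ell>0$, and let $x_1\in Z_v(y_1)$ with $|y_1-y|\le r$, $r>0$. Then $|\pi_y(x_1-x)|\le C_\ell\,r$.
\end{lemma}

\begin{proof}
Put $q=\pi_y(x_1-x)$ and $\rho^2=|q|r$. We may assume $|q|\ge r$. Then $(x_1-x)\cdot(y_1-y)\le C\rho^2$. Combining the contact inequalities for $x$ and $x_1$ gives, for $x_t=x+t(x_1-x)$ and $0\le t\le1$,
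\[
v(y')-v(y)\ge x_t\cdot(y'-y)-C\rho^2\qquad\text{on }Y.
\]
Consider the points $x'=x_t+\frac\ell2\tau+b$ with $0\le t\le c\ell$, $|\pi_yb|\le c\ell\rho$ and $|\pi_y^\perp b|\le c\ell$. For small $c$ they lie in $X$, and they fill a volume of at least $c_\ell|q|\rho^{n-1}$. If $y'=F(x')$, then
\[
0\le(x'-x_t)\cdot(y'-y)+C\rho^2\le-\tfrac14c_0\ell|y'-y|^2+c\ell\rho|y'-y|+C\rho^2.
\]
So $|y'-y|\le C_\ell\rho$. Mass balance gives $|q|\rho^{n-1}\le C_\ell\rho^n$, which is the claim.
\end{proof}

The proof of (a) applies a maximum principle to second differences, as in Caffarelli's contraction theorem \cite{C00}. The comparison of contact sets is a perturbation of the transport proof of the Pr\'ekopa--Leindler inequality \cite{M97}.

\medskip
\begin{proof}[Proof of Theorem \ref{T:global}(a)]
Let $\psi_h$ be the flow of a smooth vector field $\Xi$ on $Y$. For small $h>0$ put
\[
\bar v=\tfrac12(v\circ\psi_h+v\circ\psi_{-h}),\qquad\Omega=\{\bar v-v>Lh^2\}.
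\]
We claim that if $L$ is large, independently of $h$, then
\begin{equation}\label{strict}
\G[\bar v]>g\qquad\text{a.e.\ on }\Omega.
\end{equation}
Assume this for the moment. If $y\in\Omega$ and $x\in Z_{\bar v}(y)$, then any minimizer $y'$ of $v-s(x,\cdot)$ satisfies $(\bar v-v)(y')\ge(\bar v-v)(y)$, so $y'\in\Omega$. Thus \eqref{mass} gives $\int_\Omega\G[\bar v]\le\int_\Omega g$, and the open set $\Omega$ must be empty. Taking $\Xi$ locally equal to each coordinate field bounds $\p_{ii}v$ from above. With semiconvexity this proves (a).

To prove \eqref{strict}, fix $y\in\Omega$ such that $v$ is twice differentiable and satisfies \eqref{PDE} at both points $y_\pm=\psi_{\pm h}(y)$. Write $Z_\pm=Z_v(y_\pm)$, $\pi=\pi_y$ and $\tau=\tau(y)$.

{\em Step 1: the sets $Z_\pm$ are small and well separated.} For $x_\pm\in Z_\pm$,
\[
2Lh^2<x_+\cdot(y_+-y)+x_-\cdot(y_--y)=h\,(x_+-x_-)\cdot\Xi(y)+O(h^2).
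\]
So for large $L$ we have $|\pi(x_+-x_-)|\ge cLh$, and likewise with $\pi_{y_\pm}$ in place of $\pi$. By Lemma \ref{L:deep}, $Z_\pm$ lie within a distance of $\p X$ which tends to zero as $L\to\infty$. They are convex, so by \eqref{Xconvex} their diameters are at most some $\ell=\ell(L)\to0$.

Parametrize $Z_\pm$ by $\xi_\pm=\pi_y^\perp x_\pm$, in the normal space $\R^k$ at $y$. This changes $\Hd^k$ by a factor $1+O(h^2)$, and $\pi x_\pm$ varies by $O(h)$ on $Z_\pm$. Let $d_0\ge cLh$ be one of the values of $|\pi(x_+-x_-)|$, and put
\[
d^2=d_0^2+|\xi_+-\xi_-|^2,\qquad\text{so that}\quad d/2\le|x_+-x_-|\le2d.
\]
Let $B_\pm\ge0$ be the Hessian at $y$ of $(v-s(x_\pm,\cdot))\circ\psi_{\pm h}$. Define $F_\pm(\xi_\pm)=f(x_\pm)\det B_\pm$ on $\pi_y^\perp Z_\pm$ and zero elsewhere, and put $I_\pm=\int F_\pm$. By \eqref{PDE}, $I_\pm=(1+O(h^2))\,g(y_\pm)\,J\psi_{\pm h}(y)^2$, where $J$ denotes the Jacobian. The first order terms cancel in the product, so
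\begin{equation}\label{product}
\sqrt{I_+I_-}\ge e^{-Ch^2}g(y).
\end{equation}

{\em Step 2: contact points for $\bar v$.} Given $x_\pm\in Z_\pm$, let $\hat x=\frac12(x_++x_-)$ and write
\[
\tfrac12\big[x_+\cdot\psi_h(y')+x_-\cdot\psi_{-h}(y')\big]=\hat x\cdot y'+\mathcal E(y'),\qquad\|\mathcal E\|_{C^2(Y)}\le Chd.
\]
The function $\bar v-s(\hat x,\cdot)-\mathcal E$ is minimized at $y$, with Hessian $\frac12(B_++B_-)$. Fix a small $\varepsilon>0$, independent of $L$ and $h$. For $\varepsilon d^2\le\eta\le3\varepsilon d^2$ put
\[
\bar x=\hat x+\nabla\mathcal E(y)+\eta\tau.
\]
Since $h\le Cd/L$, for large $L$ we have $|\bar x-\hat x|\le4\varepsilon d^2$. Hence $\bar x\in X$ by \eqref{Xconvex}, and $f(\bar x)\ge e^{-Cd^2}\sqrt{f(x_+)f(x_-)}$. By \eqref{Ycurved}, the function $\mathcal E+s(\hat x-\bar x,\cdot)$ exceeds its value at $y$ by at least $(c_0\eta-Chd)|y'-y|^2\ge0$. Adding the two functions shows $\bar x\in Z_{\bar v}(y)$, with Hessian at least $\frac12(B_++B_-)$. Write $\G[\bar v](y)=\int_{\R^k}\bar F$, again using normal components. Concavity of $\log\det$ gives
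\begin{equation}\label{PL}
\bar F\big(\tfrac12(\xi_++\xi_-)+\eta\tau\big)\ge e^{-Cd^2}\sqrt{F_+(\xi_+)F_-(\xi_-)}.
\end{equation}

{\em Step 3: integration.} By Brenier's theorem \cite{B}, $F_-/I_-$ and $F_+/I_+$ admit a coupling supported on the subdifferential of a convex function on $\R^k$. Following Minty, parametrize this subdifferential by $\zeta=\frac12(\xi_++\xi_-)\in\R^k$. Then $\xi_\pm=\zeta\pm b(\zeta)$, where $b$ is $1$-Lipschitz and $S=Db$ is symmetric a.e. The law of $\zeta$ is carried by the set $E$ on which $\xi_\pm\in\pi_y^\perp Z_\pm$, and $E\subset\bar B_\ell(\zeta_0)$ for any $\zeta_0\in E$. By the area formula, this law has a density which is at most $F_\pm(\xi_\pm)\det(I\pm S)/I_\pm$ for both signs. Take the geometric mean and use $\det(I-S^2)\le e^{-|S|^2}$, where $|S|$ is the Hilbert--Schmidt norm:
\begin{equation}\label{Minty}
\sqrt{I_+I_-}\le\int_E\sqrt{F_+(\xi_+)F_-(\xi_-)}\,e^{-|S|^2/2}d\zeta.
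\end{equation}

On $\bar B_\ell(\zeta_0)$ we have $d^2=d_0^2+4|b|^2\le C$. Define
\[
\eta(\zeta)=\varepsilon d^2\Big(2+\frac{(\zeta-\zeta_0)\cdot\tau}{\ell}\Big),\qquad\Theta(\zeta)=\zeta+\eta(\zeta)\tau.
\]
The Lipschitz map $\Theta$ preserves lines parallel to $\tau$, and its Jacobian is
\[
J\Theta=1+\p_\tau\eta\ge1+\varepsilon d^2/\ell-12\varepsilon d|S|.
\]
For small $\varepsilon$ this is at least $1/2$, so $\Theta$ is injective. Now $12\varepsilon d|S|\le|S|^2/4k+Cd^2$, and $1-|S|^2/4k\ge e^{-|S|^2/2}$ because $|S|^2\le k$. Hence for $\ell$ small, that is for $L$ large,
\[
e^{-Cd^2}J\Theta\ge e^{-Cd^2}\big(1+(\varepsilon/\ell-C)d^2\big)e^{-|S|^2/2}\ge(1+d_0^2)\,e^{-|S|^2/2}.
\]
Combining this with \eqref{product}--\eqref{Minty} yields
\[
\G[\bar v](y)\ge\int_E\bar F(\Theta)\,J\Theta\,d\zeta\ge(1+cL^2h^2)\,e^{-Ch^2}g(y).
\]
For large $L$ this proves \eqref{strict}.
\end{proof}

\section{From $C^{1,1}$ to $C^{2,\alpha}$}\label{S:EK}

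We now prove Theorem \ref{T:global}(b). The argument is of Evans--Krylov type \cite{E} \cite{K}; compare \cite{CS} for equations of fractional order. Here Theorem \ref{T:flat} allows us to replace the Harnack inequality by a barrier. Its hypotheses hold for every $\alpha<1$, since $s$ is linear in $x$ and $X$ is convex.

By (a) and \eqref{PDE}, $\Hd^k(Z_v(y))\ge c$ for a.e.\ $y$, and by upper semicontinuity for every $y$. So by \eqref{Xconvex}, $Z_v(y)$ contains a point at a definite distance from $\p X$. Shifting it along $\tau(y)$ gives a point of a fixed compact subset of $X$ which $\kappa$-exposes $y$, with $\kappa$ independent of $y$. By compactness, the constants of Theorem \ref{T:flat} can then be chosen uniformly for $\bar y$ near any given $y_0$.

Take $y_0=0$ and write $Y$ locally as a graph $(y,\Gamma(y))$ over its tangent space, with $\Gamma(0)=0$ and $D\Gamma(0)=0$. Write points of $\R^m$ as $(x',\xi)\in\R^n\times\R^k$. Put
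\[
A_\xi=\xi\cdot D^2\Gamma(0),\qquad\mathcal K=\{\xi\mid(Dv(0),\xi)\in Z_v(0)\},\qquad f_0(\xi)=f(Dv(0),\xi).
\]
The set $\mathcal K$ is compact and convex, and $A_\tau\le-2c_0I$ for $\tau=\tau(0)$. A {\em tangent} is a $C^1_{loc}(\R^n)$ limit of rescalings
\[
v_r(y)=r^{-2}[v(ry)-v(0)-rDv(0)\cdot y]
\]
along a sequence $r\to0$. The tangents have uniformly bounded Hessians, and form a nonempty compact set invariant under $w\mapsto R^{-2}w(R\,\cdot)$. By Theorem \ref{T:flat}, it suffices to find one tangent which is a quadratic polynomial.

\begin{lemma}[Tangents and their equation]\label{L:tangent}
Let $w$ be a tangent.

(a) Suppose $w_j\to w$, where the $w_j$ are tangents or rescalings $v_{r_j}$ with $r_j\to0$. If $w$ is twice differentiable at $z$, then $w_j\to w$ in $C^2$ near $z$.

(b) For a.e.\ $z\in\R^n$,
\[
\G_0[w](z):=\int_{\mathcal K_w(z)}\det[D^2w(z)-A_\xi]\,f_0(\xi)\,d\xi=g(0),
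\]
where $\mathcal K_w(z)$ is the convex set of $\xi\in\mathcal K$ such that
\begin{equation}\label{support}
w(z+h)-w(z)-Dw(z)\cdot h\ge\tfrac12A_\xi(h,h)\qquad\text{for all }h\in\R^n.
\end{equation}
\end{lemma}

\begin{proof}
(a) Choose $R$ so that $w$ is within $\delta^5R^2/2$ of its Taylor polynomial on $B_{2R}(z)$. If $r$ is small and $v_r$ is $C^1$-close to $w$ on this ball, Theorem \ref{T:flat} applies at $rz$ with radius $rR$. It bounds $v_r$ in $C^{2,\alpha}$ on a fixed ball about $z$. These bounds pass to tangents close to $w$, and (a) follows.

(b) Let $v_{r_j}\to w$. For a.e.\ $z$, part (a) applies and \eqref{PDE} holds at every $y_j=r_jz$. Let $x_j(\xi)$ be the point $(Dv(y_j)-\xi\cdot D\Gamma(y_j),\xi)$. By dominated convergence, it suffices to show that the indicator of $\{\xi\mid x_j(\xi)\in Z_v(y_j)\}$ converges a.e.\ to that of $\mathcal K_w(z)$. If $x_j(\xi)\in Z_v(y_j)$ infinitely often, passing to the limit gives $\xi\in\mathcal K_w(z)$.

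Conversely, let $\xi$ be interior to $\mathcal K_w(z)$, so that $\xi\pm t\tau\in\mathcal K_w(z)$ for some $t>0$. Then $(Dv(0),\xi)$ lies in $X$ and $\kappa$-exposes $0$ for some $\kappa>0$, and \eqref{support} holds with a margin $c_0t|h|^2$. Since $x_j(\xi)$ is within $Cr_j$ of this point, the function $v-s(x_j(\xi),\cdot)$ exceeds its value at $y_j$ by at least $\kappa|y'|^2-Cr_j|y'|-Cr_j^2$. This is positive for $|y'|\ge C'r_j$. For $|y'|\le C'r_j$, rescale by $r_j$. The margin in \eqref{support}, uniform convergence, and $C^2$ convergence near $z$ show that $y_j$ is the minimizer for large $j$. Finally, the boundary of a convex set is null.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:global}(b)]
Let $w$ be a tangent and put $g_0=g(0)$.

Suppose first $n=1$, and let $q$ be the essential infimum of $w''$. Lemma \ref{L:tangent}(b) gives $g_0\le\int_{\mathcal K}(q-A_\xi)_+f_0$. Every $\xi\in\mathcal K$ with $A_\xi\le q$ lies in every $\mathcal K_w(z)$. So for a.e.\ $z$,
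\[
g_0\ge g_0+(w''(z)-q)\int_{\mathcal K\cap\{A_\xi\le q\}}f_0.
\]
The last integral is positive, so $w''=q$ as desired.

Now suppose $\log f$ is concave. Fix a unit vector $e$, let $m_e$ be the essential supremum of $\p_{ee}w$, and for $t>0$ put
\[
\bar w=\tfrac12[w(\cdot+te)+w(\cdot-te)],\qquad\Psi=w-\bar w+\tfrac12m_et^2\ge0.
\]
The set $\mathcal K_{\bar w}(y)$ contains $\frac12[\mathcal K_w(y+te)+\mathcal K_w(y-te)]$. Since $\log\det$ and $\log f_0$ are concave, the Pr\'ekopa--Leindler inequality gives $\G_0[\bar w]\ge g_0$ a.e.

{\em Step 1: ellipticity.} There is $C_1$ such that, for $y$ outside a null set and any $K>0$,
\begin{equation}\label{Pucci}
\Psi(y+h)\ge\Psi(y)+D\Psi(y)\cdot h-K|h|^2\ \ \forall h\in\R^n\quad\Longrightarrow\quad D^2\Psi(y)\le C_1KI.
\end{equation}
Indeed, if $\xi\in\mathcal K_{\bar w}(y)$, then $\xi'=\xi+(K/c_0)\tau$ satisfies \eqref{support} for $w$ at $y$. By convexity of $\mathcal K$, we have $\xi'\in\mathcal K$ except for a set of $\xi$ of measure $CK$. Moreover
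\[
D^2w-A_{\xi'}=(D^2\bar w-A_\xi)+\big(D^2\Psi-(K/c_0)A_\tau\big).
\]
Both terms are non-negative, and the first is bounded. The second has an eigenvalue at least $\mu$, the largest eigenvalue of $D^2\Psi(y)$. So the determinant increases by a factor of at least $1+\mu_+/C$. As $f_0$ is Lipschitz,
\[
g_0=\G_0[w](y)\ge(1+\mu_+/C)(g_0-CK).
\]
This gives \eqref{Pucci} for small $K$. For larger $K$ it follows from the bound on $D^2w$.

{\em Step 2: a barrier.} Choose $\nu>0$ with $4\nu+2>C_1$. Let $\beta(\sigma)=\sigma^{-\nu}$ for $\sigma\ge1$ and $\beta(\sigma)=1+\nu(1-\sigma)$ for $\sigma\le1$, so that $\beta$ is convex. We claim that if $\Psi\ge\mu>0$ on $\bar B_\rho(z)$, then
\[
\Psi(y)\ge\varphi(y):=\frac\mu{2+\nu}\,\beta\Big(\frac{|y-z|^2}{\rho^2}\Big)\qquad\text{on }\R^n.
\]
Otherwise $\Psi-\varphi$ attains a negative global minimum at some $y_1\notin\bar B_\rho(z)$. Apply Jensen's lemma \cite[Lemma A.3]{CIL} to $\Psi-\varphi+\varepsilon|y-y_1|^2$. We find points $y$ arbitrarily near $y_1$, outside the null set of Step 1, at which a small linear perturbation of this function has a global minimum. Put $\sigma=|y-z|^2/\rho^2$ and $K_0=\mu\nu\sigma^{-\nu-1}/((2+\nu)\rho^2)$. Convexity of $\beta$ gives the hypothesis of \eqref{Pucci} with $K=K_0+\varepsilon$. But the radial second derivative of $\varphi$ at $y$ is $(4\nu+2)K_0$, and $D^2\Psi\ge D^2\varphi-2\varepsilon I$. For small $\varepsilon$ this contradicts \eqref{Pucci}.

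Dividing by $t^2/2$ and letting $t\to0$, we conclude that if $m_e-\p_{ee}w\ge\mu$ a.e.\ on $B_{2\rho}(z)$, then
\begin{equation}\label{Harnack}
m_e-\p_{ee}w(y)\ge\frac\mu{2+\nu}\,\beta\Big(\frac{|y-z|^2}{\rho^2}\Big)\qquad\text{for a.e.\ }y\in\R^n.
\end{equation}

{\em Step 3: a quadratic tangent.} Choose $R_j\to\infty$, independently of $e$, so that $R_j^{-2}w(R_j\,\cdot)$ converges to a tangent $w_\infty$. Suppose $\p_{ee}w_\infty(z)<m_e$ at a point of twice differentiability. By Lemma \ref{L:tangent}(a) there are $\mu,\rho>0$ such that $m_e-\p_{ee}w\ge\mu$ on $B_{2\rho R_j}(R_jz)$ for large $j$. Letting $j\to\infty$ in \eqref{Harnack} gives
\[
m_e-\p_{ee}w\ge\frac\mu{2+\nu}\,\beta(|z|^2/\rho^2)>0\qquad\text{a.e.},
\]
contrary to the definition of $m_e$. Thus $\p_{ee}w_\infty=m_e$ a.e.\ for every $e$, and $w_\infty$ is a quadratic polynomial. Theorem \ref{T:flat} now shows $v$ is $C^{2,\alpha}$ near $y_0$. Since $y_0\in Y$ was arbitrary, the proof is complete.
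\end{proof}

\end{document}
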